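\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bi}{\mathbf{i}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[A truncated Eremenko--Sodin theorem]{A truncated Eremenko--Sodin theorem with a level of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}

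\begin{abstract}
We prove a truncated version of the Second Main Theorem of Eremenko and Sodin for arbitrary non-constant entire curves and hypersurfaces of degree at most $d$ in general position in $\PP^n$. The inequality has the exact coefficient $q-2n$ and a logarithmic error term. The truncation level is $C(n)d^n$, independently of the curve, of the hypersurfaces, and of their number. We show by examples that the order $d^n$ is optimal. Our proof uses iterated sums of filtrations and reduction to positive characteristic. We also obtain a ramification theorem and a height bound over function fields, both with the optimal dependence on $d$.
\end{abstract}

\maketitle

\section{Introduction}

In the value distribution theory of holomorphic curves, many applications of a Second Main Theorem depend on the truncation of its counting functions. For curves which are only assumed to be non-constant, the model is the following consequence of Nochka's solution \cite{Nochka} of a conjecture of Cartan.

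\begin{theorem}[Nochka]\label{Noc}
Let $H_1,\ldots,H_q$ be hyperplanes in general position in $\PP^n$. Let $f:\CC\to\PP^n$ be a non-constant holomorphic map whose image lies in none of them. Then
\[
(q-2n)T_f(r)\leq\sum_{j=1}^qN_f^{[n]}(r,H_j)+S_f(r).
\]
\end{theorem}

Here, $T_f$ is the characteristic function of $f$ with respect to $\OO(1)$, and $N_f^{[M]}(r,D)$ is the counting function of $f^*D$ in which multiplicities larger than $M$ are replaced by $M$. We write $S_f(r)$ for a quantity which is $O(\log^+T_f(r)+\log r)$ outside a set of finite Lebesgue measure. We also use the proximity function $m_f(r,D)$ and the full counting function $N_f(r,D)$ (see \cite{NW}). A hypersurface is a non-zero effective divisor, and hypersurfaces in $\PP^n$ are in general position if at most $n$ of them pass through any point.

The corresponding defect relation for hypersurfaces was conjectured by Shiffman \cite{Shiffman}, and was proved by Eremenko and Sodin \cite{ES} using potential theory.

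\begin{theorem}[Eremenko--Sodin]\label{ESthm}
Let $D_1,\ldots,D_q$ be hypersurfaces in general position in $\PP^n$, of degrees $d_1,\ldots,d_q$. Let $f:\CC\to\PP^n$ be a non-constant holomorphic map whose image lies in none of them, and let $\epsilon>0$. Then
\[
(q-2n-\epsilon)T_f(r)\leq\sum_{j=1}^q\frac1{d_j}N_f(r,D_j)
\]
for all $r$ outside a set of finite logarithmic measure.
\end{theorem}

Both the truncation and the logarithmic error term of Theorem \ref{Noc} are absent here. The question of truncating the counting functions in Theorem \ref{ESthm} is recorded as open by Huynh, Vu and Xie \cite[Section 1]{HVX}; see also \cite[Section 1]{DQ}. Our main theorem restores both features, on an arbitrary projective variety.

\begin{theorem}\label{mthm}
Let $X\subset\PP^\ell$ be a complex projective variety of dimension $n$, which is the common zero set of forms of degree at most $d$. Let $D_1,\ldots,D_q$ be hypersurfaces in $\PP^\ell$ of degrees $d_j\leq d$, such that at most $m$ of them pass through any point of $X$, where $q>2m$. Put
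\[
\kappa=4m(\ell^2+2m),\qquad M=\kappa^{n^2}(\deg X)\,d^n.
\]
Then every non-constant holomorphic map $f:\CC\to X$ whose image lies in none of the $D_j$ satisfies
\[
(q-2m)T_f(r)\leq\sum_{j=1}^q\frac1{d_j}N_f^{[M]}(r,D_j)+S_f(r).
\]
\end{theorem}

Taking $X=\PP^n$ and $m=n$ gives the statement in the classical setting.

\begin{corollary}\label{Pn}
Let $f$ and $D_1,\ldots,D_q$ be as in Theorem \ref{ESthm}. Let $d=\max_jd_j$ and $M=(4n^2(n+2))^{n^2}d^n$. Then
\begin{equation}\label{Pneq}
(q-2n)T_f(r)\leq\sum_{j=1}^q\frac1{d_j}N_f^{[M]}(r,D_j)+S_f(r).
\end{equation}
\end{corollary}

The constant $2n$ is already sharp for hyperplanes. As for the level, we show in Theorem \ref{lower} that if $n,d\geq2$, then any $M$ for which \eqref{Pneq} holds for all hypersurfaces of degree $d$ in general position satisfies
\begin{equation}\label{lowereq}
M\geq\frac{d^n}{12\cdot n!}.
\end{equation}
This remains true if $2n$ is replaced by $2n+1$. Thus, for each fixed $n\geq2$, the least possible truncation level in the theorem of Eremenko and Sodin has order exactly $d^n$. We do not claim that the dependence on $n$ is optimal.

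The same order appears in the following ramification theorem, and the examples of Theorem \ref{lower} show that it is again optimal.

\begin{corollary}\label{ram}
Let $D_1,\ldots,D_q$ and $M$ be as in Corollary \ref{Pn}. Let $f:\CC\to\PP^n$ be a holomorphic map whose image lies in none of the $D_j$. Suppose that every point of $f^*D_j$ has multiplicity at least $\mu_j\in\{1,2,\ldots,\infty\}$, and that
\[
\sum_{j=1}^q\left(1-\frac M{\mu_j}\right)>2n.
\]
Then $f$ is constant.
\end{corollary}

Using the technique of Heier and Levin \cite{HL} of enlarging closed subschemes to general divisors, we may also allow targets of any codimension. We use the convention $\dim\emptyset=-1$.

\begin{corollary}\label{subsch}
Let $X$, $d$ and $M$ be as in Theorem \ref{mthm}, with $m\geq n$. Let $V_1,\ldots,V_q$ be closed subschemes of $X$, with $V_j$ cut out on $X$ by forms of degree $d_j\leq d$. Suppose that $\dim\bigcap_{j\in I}V_j\leq m-|I|$ whenever $1\leq|I|\leq m+1$. Then every non-constant holomorphic map $f:\CC\to X$ whose image lies in none of the $V_j$ satisfies
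\[
\sum_{j=1}^q\frac1{d_j}\left(m_f(r,V_j)+N_f(r,V_j)-N_f^{[M]}(r,V_j)\right)\leq2mT_f(r)+S_f(r).
\]
\end{corollary}

The closest earlier results concern algebraically non-degenerate curves. For these, Ru \cite{Ru} replaced $2n$ by $n+1$ in Theorem \ref{ESthm}, using a filtration of Corvaja and Zannier \cite{CZ}. Yan and Chen \cite{YC} truncated Ru's inequality, and An and Phuong \cite{AP} obtained a level of order $\delta^{n+1}\epsilon^{-n}$, where $\delta$ is the least common multiple of the $d_j$.

To treat an arbitrary curve, one may pass to its Zariski closure $Z$, on which the hypersurfaces are in subgeneral position. If $k=\dim Z$, the theorem of Dethloff and Quang \cite{DQ} then has a level of order $\delta^{k^2+k}(\deg Z)^{k+1}\epsilon^{-k}$. It requires a B\'ezout-type hypothesis, and its bound for the total defect can be quadratic in $n$. Quang and An \cite{QA} obtained a smaller level, at the cost of a total defect which grows with $\delta$. The problem of reaching Nochka's constant $2m-k+1$ for non-degenerate curves is the subject of the recent preprints \cite{NC,Bir}. That constant occurs in Proposition \ref{asymp} below, which we prove directly, and we claim no novelty for the constant itself. Our lower bound comes from degenerate curves, and we do not determine the best level in Ru's theorem.

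Our argument applies equally to function fields. There it gives the algebraic hyperbolicity of the complement of the hypersurfaces, with a constant of order $d^{n-1}$. For $X=\PP^n$ and $m=n$, this order is optimal by Theorem \ref{lower}.

\begin{theorem}\label{ff}
Let $X$, $D_1,\ldots,D_q$ and $\kappa$ be as in Theorem \ref{mthm}. Let $C$ be a non-singular projective curve of genus $g$, and let $f:C\to X$ be a non-constant morphism whose image lies in none of the $D_j$. Let $S=f^{-1}(D_1\cup\cdots\cup D_q)$. Then
\[
(q-2m)\deg f^*\OO(1)\leq\kappa^{n^2}(\deg X)\,d^{n-1}\,(2g-2+|S|).
\]
\end{theorem}

The proof of Theorem \ref{mthm} uses Wronskians of spaces of forms, and makes no use of potential theory. The level is governed by the dimensions of these spaces, so the point is to find suitable spaces in a degree which is linear in $d$, however singular the Zariski closure of the curve may be. We first produce a form of large weight for an iterated sum of filtrations, with no control on its degree. We then lower the degree by extracting Frobenius roots in characteristic $p$. This leaves enough room to dispense with $\epsilon$, unless the image of $f$ lies in an algebraic curve of degree $O(d^{n-1})$. In that case the one-dimensional Second Main Theorem applies.

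Section \ref{background} collects three lemmas, on filtrations, on equations of subvarieties, and on the Frobenius map. Theorems \ref{mthm} and \ref{ff} and the corollaries are proved in Section \ref{proofs}. Section \ref{examples} contains the examples which give \eqref{lowereq}.

\section{Background material}\label{background}

All varieties are irreducible, and $\NN$ includes $0$. Let $V$ be a vector space of finite dimension $h\geq1$. By a \emph{filtration} on $V$ we mean a family of subspaces $(F^t)_{t\in\RR}$ of the form
\[
F^t=\operatorname{span}\{v_i\mid\lambda_i\geq t\},
\]
where $v_1,\ldots,v_h$ is a basis and $\lambda_1\geq\cdots\geq\lambda_h\geq0$. Such a basis is \emph{adapted} to $F$, and the $\lambda_i=\lambda_i(F)$ are the \emph{weights} of $F$. We put
\[
\deg F=\sum_i\lambda_i,\qquad\mu(F)=\frac{\deg F}h,\qquad\max F=\lambda_1,
\]
and $F(v)=\max\{t\mid v\in F^t\}$ for $v\neq0$. The sum of the values of $F$ on any basis is at most $\deg F$. The induced filtration on a non-zero subspace $U$ is denoted by $F|U$.

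\begin{definition}
The \emph{sum} of two filtrations $F$ and $G$ on $V$ is given by
\[
(F*G)^t=\sum_{a+b=t}F^a\cap G^b.
\]
This operation is not associative, and iterated sums are always formed from left to right.
\end{definition}

This is the usual addition of filtrations; see for instance \cite{Cornut}. Any two filtrations have a common adapted basis. Such a basis is adapted to $F*G$, and the weights of its vectors add. It follows that
\begin{equation}\label{basic}
\begin{gathered}
F(v)+G(v)\leq(F*G)(v)\leq F(v)+\max G,\\
\deg((F*G)|U)=\deg(F|U)+\deg(G|U)\quad\text{if }U=F^t\neq0.
\end{gathered}
\end{equation}
In particular, $\deg(F*G)=\deg F+\deg G$. Our first lemma compares iterated sums with the maximal slope in the sense of Faltings and W\"ustholz \cite{FW}.

\begin{lemma}\label{growth}
Let $F_1,\ldots,F_s$ be filtrations on $V$, and let
\[
\mu^*=\max_{0\neq U\subset V}\sum_{i=1}^s\mu(F_i|U).
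\]
Let $G_0$ be the filtration with all weights zero, and let $G_{k+1}=G_k*F_1*\cdots*F_s$. Then $\max G_k\leq k\mu^*+O(1)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $\beta=\sum_i\max F_i$, and let $\sigma_t(G)$ be the sum of the $t$ largest weights of $G$. We claim that
\begin{equation}\label{step}
\sigma_t(G_{k+1})\leq\sigma_t(G_k)+t\mu^*
\end{equation}
if $t\in\{0,h\}$, or if $\lambda_t(G_k)-\lambda_{t+1}(G_k)>\beta$. For $t\in\{0,h\}$ this follows from the additivity of the degree. Otherwise, let $U$ be the member of $G_k$ of dimension $t$. Passing from $G_k$ to $G_k*F_1*\cdots*F_i$ increases the value of each vector by an amount between $0$ and $\beta$. Hence $U$ is a member of all of these filtrations, and \eqref{step} follows from \eqref{basic}.

For $t=0,\ldots,h$, put
\[
\Theta_k(t)=\sigma_t(G_k)-tk\mu^*-(\beta+1)t(h-t).
\]
Let $t$ maximize $\Theta_{k+1}$. If $0<t<h$, then comparing with $t-1$ and $t+1$ gives $\lambda_t(G_{k+1})-\lambda_{t+1}(G_{k+1})\geq2\beta+2$, and so $\lambda_t(G_k)-\lambda_{t+1}(G_k)>\beta$. Thus \eqref{step} applies in every case, and $\max\Theta_{k+1}\leq\max\Theta_k$. Since $\max\Theta_0=0$, we get $\Theta_k(1)\leq0$ for all $k$, which proves the lemma.
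\end{proof}

A filtration on a graded algebra means a filtration on each graded piece. It is \emph{multiplicative} if $F^aF^b\subset F^{a+b}$ for all $a,b$. In that case each $F^t$ is an ideal. It is immediate from the definition that a sum of multiplicative filtrations is multiplicative. We write
\[
\tau(F)=\sup\left\{\frac{F(g)}{\deg g}\ \middle|\ g\neq0\text{ homogeneous of positive degree}\right\}.
\]

The next lemma is a standard application of multiplier ideals, for which we refer to \cite[Chapter 9]{Laz}.

\begin{lemma}\label{equations}
Let $Y\subset\PP^\ell_\CC$ be an irreducible component, of codimension $k\geq1$, of the common zero set of some forms of degree $u_0$. Then there are forms $P_1,\ldots,P_k$ of degree $ku_0$ which vanish on $Y$ and have linearly independent differentials at a general point of $Y$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the ideal sheaf generated by the given forms, and let $t$ be its log canonical threshold at the generic point of $Y$. Blowing up $Y$ shows that $t\leq k$. At that point, the multiplier ideal $\cJ=\cJ(\mathfrak a^t)$ is a proper radical ideal whose zero set is $Y$, so it equals the ideal of $Y$. By Nadel's vanishing theorem, $H^i(\PP^\ell,\cJ(v))=0$ whenever $i>0$ and $v+\ell+1>tu_0$. Therefore $\cJ$ is $ku_0$-regular, and $\cJ(ku_0)$ is globally generated. We may take $k$ general sections of it.
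\end{proof}

Finally, we construct Frobenius roots on a singular variety, with control of the degree. The construction uses the classical B\'ezoutian embedding of the canonical module (cf.\ \cite{SS,LS}).

\begin{lemma}\label{frob}
Let $K$ be an algebraically closed field of characteristic $p>0$. Let $R=K[x_0,\ldots,x_\ell]/\mathfrak p$ be a graded domain of dimension $y+1$ which is finite over $A=K[x_0,\ldots,x_y]$. Let $P_1,\ldots,P_{\ell-y}\in\mathfrak p$ be forms such that $J=\det(\partial P_i/\partial x_{y+j})$ is non-zero in $R$, and let $b=\deg J$. (If $y=\ell$, then $J=1$.) Then there is a constant $b'$ with the following property. For every non-zero $g\in R_v$ and every $e\geq1$, there is an additive map $\Phi:R\to R$ such that
\[
\Phi(a^{p^e}w)=a\Phi(w)\qquad\text{for all }a,w\in R,
\]
and $\Phi(g)$ is non-zero and homogeneous of degree at most $b+(v+b')/p^e$.
\end{lemma}

\begin{proof}
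Write $x=(x_0,\ldots,x_y)$ and $z_j=x_{y+j}$. Choose forms $P_{ij}$ with
\[
P_i(x,z)-P_i(x,z')=\sum_jP_{ij}(x,z,z')(z_j-z_j'),
\]
and let $\Delta$ be the image of $\det(P_{ij})$ in $R\otimes_AR$. It is homogeneous of degree $b$, and multiplication maps it to $J$. By Cramer's rule, $\Delta$ is annihilated by each $z_j\otimes1-1\otimes z_j$. Hence $(a\otimes1)\Delta=(1\otimes a)\Delta$ for all $a\in R$, and the map
\[
\iota:\Hom_A(R,A)\to R,\qquad\iota(\phi)=(1\otimes\phi)(\Delta),
\]
is $R$-linear. Since $J\neq0$, the element $\Delta$ remains non-zero over the fraction field of $A$, and so $\iota\neq0$. As $\Hom_A(R,A)$ is a torsion-free $R$-module of rank one, $\iota$ is injective.

Since $R$ is a finite torsion-free graded $A$-module, there are finitely many homogeneous $A$-linear maps $R\to A$ with zero common kernel. Let $b'$ bound their degrees, and choose one of them, $\psi$, with $\psi(g)\neq0$. Every $w\in A$ is uniquely of the form $\sum_\alpha x^\alpha\pi_\alpha(w)^{p^e}$, where $0\leq\alpha_i<p^e$ and $\pi_\alpha(w)\in A$. Choose $\alpha$ with $\pi_\alpha(\psi(g))\neq0$. For $w\in R$, the map
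\[
\phi_w(a)=\pi_\alpha(\psi(a^{p^e}w))
\]
belongs to $\Hom_A(R,A)$, and we define $\Phi(w)=\iota(\phi_w)$. This map is additive, and the required identity follows from the $R$-linearity of $\iota$. Finally, $\phi_g(1)\neq0$, and $\phi_g$ is homogeneous of degree $(v+\deg\psi-|\alpha|)/p^e$. This gives the assertions about $\Phi(g)$.
\end{proof}

\section{Proofs of Theorem \ref{mthm}, Theorem \ref{ff}, and the corollaries}\label{proofs}

We first prove two propositions in the following setting. Let $Y\subset\PP^\ell$ be a variety of dimension $y\geq1$ over an algebraically closed field $K$, with homogeneous coordinate ring $R$. Let $Q_1,\ldots,Q_q\in R$ be non-zero homogeneous elements of degrees $1\leq d_j\leq d$. Assume that $q>m$, and that at most $m$ of the $Q_j$ vanish at any point of $Y$.

Let $\cC$ be the set of vectors $c\in\RR_{\geq0}^q$ with at most $m$ non-zero coordinates. We write $|c|=\sum_jc_j$, and $(c-t)_+$ for the vector with coordinates $\max(c_j-t,0)$. Vectors are compared coordinatewise. For $c\in\cC$, let $F_c$ be the multiplicative filtration on $R$ in which $F_c^t$ is the ideal generated by the products
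\[
Q^{\bi}=Q_1^{i_1}\cdots Q_q^{i_q}\qquad\text{with}\qquad\sum_ji_jd_jc_j\geq t.
\]

\begin{proposition}\label{asymp}
Let $c^1,\ldots,c^s\in\cC$ and $G=F_{c^1}*\cdots*F_{c^s}$. Then
\[
\sum_{i=1}^s|c^i|\leq(2m-y+1)\,\tau(G).
\]
\end{proposition}

The function $\rho$ in the proof is the normalized Chow weight, as used by Evertse and Ferretti \cite{EF}. The bookkeeping at the end is a weighted form of that in the algorithm of Misra and Gries \cite{MG}.

\begin{proof}
Let $\delta$ be a common multiple of the $d_j$, and let $\xi_j=Q_j^{\delta/d_j}$. Let $B=K[\xi_1,\ldots,\xi_q]\subset R$, graded so that each $\xi_j$ has degree one. Then $R$ is finite over $B$, so that $\dim B=y+1$. Moreover, any $m+1$ of the $\xi_j$ generate an ideal of finite colength in $B$. By Krull's theorem,
\begin{equation}\label{krull}
\dim B/(\xi_j\mid j\in I)\leq m+1-|I|\qquad\text{if }|I|\leq m.
\end{equation}
In particular, $y\leq m$. For $c\in\RR^q_{\geq0}$, let $E_c^t\subset B$ be the span of the monomials $\xi^{\bi}$ with $\bi\cdot c\geq t$. Let $H_i=E_{c^1}*\cdots*E_{c^i}$, and let $H_0$ have all weights zero. Since $E_c^t\subset F_c^{\delta t}$ for $c\in\cC$, we have $H_s^t\subset G^{\delta t}$. Thus $\tau:=\tau(H_s)\leq\tau(G)$, and it suffices to prove the inequality with $\tau$ in place of $\tau(G)$.

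Given $c\in\RR_{\geq0}^q$, list the monomials of each degree by decreasing $\bi\cdot c$, breaking ties lexicographically. Let $\Sigma_c\subset\NN^q$ be the set of exponents of those monomials which are not linear combinations in $B$ of earlier ones. These monomials form a basis adapted to $E_c$, with weights $\bi\cdot c$. The ordering is compatible with multiplication, so $\Sigma_c$ is the complement of a monomial ideal. It is therefore a finite disjoint union of sets $\mathbf a+\NN^J$, with $J\subset\{1,\ldots,q\}$. By the growth of the Hilbert function of $B$, the largest value of $|J|$ is $y+1$.

Let $\omega(c)\in[0,1]^q$ be the average of the indicator vectors of $J$, taken over the pieces with $|J|=y+1$. The mean of the elements of $\Sigma_c$ of degree $v$ is $v\omega(c)/(y+1)+o(v)$. Hence
\[
\rho(c):=\omega(c)\cdot c=(y+1)\lim_{v\to\infty}\frac{\mu(E_c|B_v)}v.
\]
As the degree is additive under sums of filtrations, we obtain
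\begin{equation}\label{rho}
\sum_{i=1}^s\rho(c^i)\leq(y+1)\tau.
\end{equation}

It remains to estimate the excess $\cE(c)=|c|-\rho(c)$. Evaluating $E_c$ on the basis given by $\Sigma_{c'}$ shows that $\omega(c')\cdot c\leq\rho(c)$ for every $c'$. Thus
\[
\cE(c)=\min_{c'\in\RR^q_{\geq0}}\sum_j(1-\omega_j(c'))c_j.
\]
In particular, $\cE$ is continuous, non-decreasing and superadditive. We claim that
\begin{equation}\label{cut}
\cE(c)\leq\cE((c-t)_+)+(m-y)t\qquad\text{for }c\in\cC,\ t\geq0.
\end{equation}
By continuity and by subdividing the interval $[0,t]$, we may assume that $c$ and $c'=(c-t)_+$ have the same support $I$. Then
\[
\cE(c)\leq\cE(c')+t\sum_{j\in I}(1-\omega_j(c')).
\]
Consider a piece $\mathbf a+\NN^J$ of $\Sigma_{c'}$ with $|J|=y+1$. The monomials in the $\xi_j$ with $j\in J\setminus I$ are basis elements of weight zero, while the basis elements of positive weight span the ideal $(\xi_j\mid j\in I)$. So these $\xi_j$ are algebraically independent modulo that ideal, and \eqref{krull} gives $|J\setminus I|\leq m+1-|I|$. Equivalently, $|I\setminus J|\leq m-y$. Averaging over the pieces gives $\sum_{j\in I}(1-\omega_j(c'))\leq m-y$, which proves \eqref{cut}.

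For $i=0,\ldots,s$, put
\[
a_{ij}=\lim_{k\to\infty}\frac{H_i(\xi_j^k)}k,\qquad a_i=\min_ja_{ij},\qquad w^i=(a_{ij}-a_i)_{1\leq j\leq q}.
\]
The limits exist by multiplicativity, and are finite by \eqref{basic}. We claim that $w^i\in\cC$. If not, there are $\alpha>a_i$ and $k\geq1$ such that $H_i(\xi_j^k)\geq k\alpha$ for $m+1$ values of $j$. The ring $B$ is finite over the subring generated by these $m+1$ powers. Hence $H_i\geq\alpha v-O(1)$ on $B_v\setminus\{0\}$. This gives $a_{ij}\geq\alpha$ for every $j$, a contradiction.

By \eqref{basic}, $a_{ij}\geq a_{i-1,j}+c^i_j$. With $t=a_i-a_{i-1}\geq0$, it follows that
\[
w^i\geq(w^{i-1}+c^i-t)_+\geq(w^{i-1}-t)_++(c^i-t)_+.
\]
Applying $\cE$ and using \eqref{cut} twice, we get
\[
\cE(w^i)\geq\cE(w^{i-1})+\cE(c^i)-2(m-y)(a_i-a_{i-1}).
\]
The coordinates of $w^s$ are at most $\tau-a_s$, so \eqref{cut} also gives $\cE(w^s)\leq(m-y)(\tau-a_s)$. Summing over $i$, we find that
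\[
\sum_{i=1}^s\cE(c^i)\leq(m-y)(\tau-a_s)+2(m-y)a_s\leq2(m-y)\tau.
\]
Adding \eqref{rho} completes the proof.
\end{proof}

We now pass to a bounded degree. The use of Frobenius roots below follows the proof of Skoda's theorem for test ideals (see \cite{HT}).

\begin{proposition}\label{finite}
Suppose that $K=\CC$ and $y\geq2$, and that $Y$ is an irreducible component of the common zero set of a (possibly empty) family of forms of degree $u_0\geq d$. Let $u=\kappa u_0$, where $\kappa=4m(\ell^2+2m)$. Then there are finitely many non-zero subspaces $U_i\subset R_u$, and numbers $\theta_i\geq0$ with sum $1$, such that
\[
\sum_i\theta_i\,\mu(F_c|U_i)\geq\frac u{2m}|c|\qquad\text{for all }c\in\cC.
\]
\end{proposition}

\begin{proof}
Put
\[
\gamma=\frac{4m-1}{4m(2m-1)}>\frac1{2m}.
\]
We first show that for any $c^1,\ldots,c^s\in\cC$ there is a non-zero subspace $U\subset R_u$ with
\begin{equation}\label{slope}
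\sum_{i=1}^s\mu(F_{c^i}|U)\geq\gamma u\sum_{i=1}^s|c^i|.
\end{equation}

If $y<\ell$, choose $P_1,\ldots,P_{\ell-y}$ by Lemma \ref{equations}. In general linear coordinates, $R$ is finite over $\CC[x_0,\ldots,x_y]$, and the determinant $J$ of Lemma \ref{frob} is non-zero in $R$. Its degree $b$ satisfies $b+1\leq\ell^2u_0$. This also holds for $y=\ell$, when $b=0$.

All of these data are defined over a finitely generated $\mathbb Z$-algebra $\Lambda\subset\CC$. We invert a non-zero element of $\Lambda$ so that every geometric fiber satisfies the standing assumptions of this section, is finite over the first $y+1$ coordinates, and has $J\neq0$. By generic flatness, we may also assume that $R_u$ and the finitely many subspaces $F_{c^i}^t\cap R_u$ extend to a vector bundle and subbundles whose formation commutes with base change.

The subspaces satisfying \eqref{slope} then form a finite union of intersections of Schubert varieties in relative Grassmannians over $\Lambda$. This scheme is proper over $\Lambda$, so its image in $\Spec\Lambda$ is closed. The closed points of $\Spec\Lambda$ are dense and have finite residue fields. It therefore suffices to prove \eqref{slope} in characteristic $p>0$, under the hypotheses of Lemma \ref{frob} and with $b+1\leq\ell^2u_0$.

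In that situation, let $G$ be the iterated sum of the filtrations $F_c$ for any finite sequence of vectors $c\in\cC$, and let $\sigma$ be the sum of the numbers $|c|$ over the sequence. A map $\Phi$ as in Lemma \ref{frob} sends $Q^{\bi}R$ into $Q^{\lfloor\bi/p^e\rfloor}R$. Therefore $\Phi(F_c^t)\subset F_c^{t/p^e-d|c|}$. Since $\Phi$ is additive, induction on the length of the sequence gives
\begin{equation}\label{root}
\Phi(G^t)\subset G^{t/p^e-d\sigma}.
\end{equation}

Let $g_0\in R$ be non-zero and homogeneous of degree $v_0>0$. For $p^e\geq b'$, apply Lemma \ref{frob} to $g=g_0^k$, where $k=\lfloor p^e(u-b-1)/v_0\rfloor$. Then $\Phi(g)$ is non-zero and of degree at most $u$. Multiplying it by a power of $x_0$ and using \eqref{root}, we see that
\[
\max(G|R_u)\geq\frac{kG(g_0)}{p^e}-d\sigma.
\]
Now let $e\to\infty$ and take the supremum over $g_0$. Since $y\geq2$, Proposition \ref{asymp} gives
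\[
\max(G|R_u)\geq(u-b-1)\tau(G)-d\sigma\geq\frac{u-b-1-(2m-1)d}{2m-1}\,\sigma\geq\gamma u\sigma.
\]
In the last step we used that $b+1+(2m-1)d\leq(\ell^2+2m)u_0=u/(4m)$. We apply this to the sequence obtained by repeating $c^1,\ldots,c^s$ arbitrarily many times. Lemma \ref{growth} then yields \eqref{slope}.

We return to $K=\CC$. As $2m\gamma>1$, there is a finite set $\cC_0\subset\cC$ of vectors $c'$ with $|c'|=1$, such that every $c\in\cC$ satisfies
\[
c\geq\frac{|c|}{2m\gamma}\,c'\qquad\text{for some }c'\in\cC_0.
\]
Indeed, one rounds the coordinates of $c/|c|$ down to a fine grid and rescales. As $U$ varies, the vector $(\mu(F_{c'}|U))_{c'\in\cC_0}$ takes only finitely many values. For every probability vector $(t_{c'})$, inequality \eqref{slope} applied to the vectors $t_{c'}c'$ gives a subspace $U$ with $\sum t_{c'}\mu(F_{c'}|U)\geq\gamma u$. By the minimax theorem for finite matrices, there are subspaces $U_i$ and a probability vector $(\theta_i)$ with
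\[
\sum_i\theta_i\,\mu(F_{c'}|U_i)\geq\gamma u\qquad\text{for all }c'\in\cC_0.
\]
The proposition follows, since $\mu(F_c|U)$ is non-decreasing and homogeneous in $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm}]
Let $Z$ be the Zariski closure of the image of $f$. For $i=0,\ldots,n$, let $Z_i$ be the common zero set of the forms of degree $\kappa^id$ which vanish on $Z$. Then
\[
X\supset Z_0\supset Z_1\supset\cdots\supset Z_n\supset Z.
\]
The largest dimension of a component of $Z_i$ containing $Z$ is non-increasing in $i$ and lies between $1$ and $n$. Hence, for some $i<n$, the sets $Z_i$ and $Z_{i+1}$ have a common component $Y$ containing $Z$. Put $u_0=\kappa^id$ and $u=\kappa u_0\leq\kappa^nd$. Then $Y$ is a component of a set defined by forms of degree $u_0$, and
\begin{equation}\label{nondeg}
\text{every form of degree $u$ which vanishes on $Z$ vanishes on $Y$.}
\end{equation}

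Let $R$ be the homogeneous coordinate ring of $Y$, and put $L=M/d$. By \cite{Chardin}, the Hilbert function of $X$ in degree $u$ is at most $(\deg X)\binom{u+n}n\leq(n+1)(\deg X)u^n$. If $Y$ is a curve, B\'ezout's theorem gives $\deg Y\leq(\deg X)u_0^{n-1}$. Since $m(n+1)\leq\kappa$, we obtain
\begin{equation}\label{size}
\frac{m\dim R_u}u\leq L,\qquad\text{and}\qquad m\deg Y\leq L\ \text{ if }\dim Y=1.
\end{equation}

Let $Q_j$ be a form defining $D_j$, normalized so that $|Q_j(x)|\leq\|x\|^{d_j}$. We identify $f$ with a reduced representation. For $z\in\CC$, let
\[
\nu(z)=\left(\frac{\ord_zQ_j(f)}{d_j}\right)_{1\leq j\leq q}\in\cC.
\]
For a non-negative function $\varphi$ on $\CC$ with discrete support, let $N(r,\varphi)$ be its counting function. We will prove that
\begin{equation}\label{strong}
(q-2m)T_f(r)\leq N(r,\min(|\nu|,L))+S_f(r).
\end{equation}
This implies the theorem, because $\min(|\nu(z)|,L)\leq\sum_jd_j^{-1}\min(\ord_zQ_j(f),M)$.

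Suppose first that $\dim Y\geq2$. We follow Cartan's argument, in the form given by Vojta \cite{Vojta}. For $x\in Y\setminus\bigcup_jD_j$, consider the $q$ non-negative numbers $\log\|x\|-d_j^{-1}\log|Q_j(x)|$. Let $c(x)\in\cC$ be obtained by keeping the $m$ largest and replacing the others by zero. By compactness, the discarded numbers are bounded independently of $x$. Hence
\begin{equation}\label{prox}
\sum_{j=1}^q\frac{m_f(r,D_j)}{d_j}=\int_0^{2\pi}|c(f(re^{i\vartheta}))|\frac{d\vartheta}{2\pi}+O(1).
\end{equation}

Let $U\subset R_u$ be a subspace of dimension $h\geq1$. Let $W_U$ be the Wronskian of the functions $P(f)$, where $P$ runs over a basis of $U$. It is not identically zero by \eqref{nondeg}, and a change of basis multiplies it by a non-zero constant.

Each $F_c^t\cap R_u$ is a sum of some of the finitely many non-zero spaces $Q^{\bi}R\cap R_u$. So we may fix a finite set of bases of $U$ which contains a basis adapted to $F_c|U$ for every $c\in\cC$. We may also fix finitely many expressions of their elements in the form $\sum Q^{\bi}g_{\bi}$ which exhibit all of their weights. If $\cB$ is one of these bases, adapted to $F_{c(x)}|U$, it follows that
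\[
\deg(F_{c(x)}|U)\leq\sum_{P\in\cB}\log\frac{\|x\|^u}{|P(x)|}+O(1),
\]
uniformly in $x$. Therefore
\[
\deg(F_{c(f)}|U)\leq hu\log\|f\|-\log|W_U|+\sum_{\cB}\log^+\frac{|W_U|}{\prod_{P\in\cB}|P(f)|}+O(1).
\]
Each quotient in the last sum is the absolute value of a polynomial in higher logarithmic derivatives of ratios of the functions $P(f)$. By Jensen's formula and the lemma on the logarithmic derivative,
\begin{equation}\label{cartan}
\int_0^{2\pi}\mu(F_{c(f(re^{i\vartheta}))}|U)\frac{d\vartheta}{2\pi}+\frac1hN(r,\ord W_U)\leq uT_f(r)+S_f(r).
\end{equation}

At a point $z\in\CC$, we have $\ord_zP(f)\geq F_{\nu(z)}(P)$ for all non-zero $P\in U$. Computing $W_U$ in a basis adapted to $F_{\nu(z)}|U$ gives
\begin{equation}\label{wr}
\frac1h\ord_zW_U\geq\mu(F_{\nu(z)}|U)-\frac{h-1}2.
\end{equation}
Now take $U_i$ and $\theta_i$ from Proposition \ref{finite}, and put
\[
\varphi(z)=\frac{2m}u\sum_i\theta_i\frac{\ord_zW_{U_i}}{\dim U_i}.
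\]
By \eqref{wr} and \eqref{size}, we have $\varphi\geq\max(|\nu|-L,0)$. By \eqref{prox} and \eqref{cartan},
\[
\sum_{j=1}^q\frac{m_f(r,D_j)}{d_j}+N(r,\varphi)\leq2mT_f(r)+S_f(r).
\]
The First Main Theorem states that the first sum equals $qT_f(r)-N(r,|\nu|)+O(1)$. This proves \eqref{strong} when $\dim Y\geq2$.

Suppose now that $Y$ is a curve, and let $\tilde f:\CC\to\tilde Y$ be the lift of $f$ to its normalization. Write the pull-back of $\sum_jd_j^{-1}D_j$ to $\tilde Y$ as $\sum_{P\in\Sigma}a_PP$, with all $a_P>0$. Each $d_j^{-1}D_j$ has degree $\deg Y$ on $\tilde Y$, so
\begin{equation}\label{curve}
\sum_{P\in\Sigma}a_P=q\deg Y,\qquad a_P\leq m\deg Y\leq L.
\end{equation}
The curve $\tilde Y$ has genus $0$ or $1$, and the Second Main Theorem for curves gives
\[
\sum_{P\in\Sigma}\left(m_{\tilde f}(r,P)+N_{\tilde f}(r,P)-N^{[1]}_{\tilde f}(r,P)\right)\leq\frac2{\deg Y}T_f(r)+S_f(r).
\]
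(In genus $1$, the first term on the right is not needed.) Each summand is bounded from below. Multiplying by $m\deg Y$ and using \eqref{curve} and the First Main Theorem, we obtain
\[
qT_f(r)-\sum_{P\in\Sigma}a_PN^{[1]}_{\tilde f}(r,P)\leq2mT_f(r)+S_f(r).
\]
If $\tilde f(z)=P\in\Sigma$, then $a_P\leq\min(|\nu(z)|,L)$. Thus \eqref{strong} holds in this case as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ff}]
Define $Y$, $u$, $L$ and $\nu$ as in the preceding proof. Put $T=\deg f^*\OO(1)$ and $\chi=2g-2+|S|$, so that $\sum_{z\in S}|\nu(z)|=qT$. We have to show that $(q-2m)T\leq L\chi$.

Suppose that $\dim Y\geq2$. For $U\subset R_u$ of dimension $h\geq1$, the Wronskian $W_U$ is a non-zero section of $f^*\OO(hu)\otimes K_C^{\otimes h(h-1)/2}$. Summing \eqref{wr} over $S$ gives
\[
\sum_{z\in S}\mu(F_{\nu(z)}|U)\leq uT+\frac{h-1}2\chi.
\]
By Proposition \ref{finite},
\[
(q-2m)T\leq\frac mu\sum_i\theta_i(\dim U_i-1)\,\chi.
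\]
In particular $\chi>0$, and the assertion follows from \eqref{size}.

If $Y$ is a curve, then $|\Sigma|\geq q/m$ by \eqref{curve}. The Riemann--Hurwitz formula for $C\to\tilde Y$ gives $\chi\geq(|\Sigma|-2)T/\deg Y$. Hence $(q-2m)T\leq m(\deg Y)\chi\leq L\chi$.
\end{proof}

Corollary \ref{Pn} is a special case of Theorem \ref{mthm}, being trivial for $q\leq2n$. The other two corollaries have short proofs.

\begin{proof}[Proof of Corollary \ref{ram}]
Suppose that $f$ is non-constant. Replacing $f(z)$ by $f(e^z)$ preserves the hypotheses, so we may assume that $\log r=o(T_f(r))$. We have
\[
N_f^{[M]}(r,D_j)\leq\frac M{\mu_j}N_f(r,D_j)\leq\frac M{\mu_j}d_jT_f(r)+O(1).
\]
Substituting this into \eqref{Pneq} gives $\sum_j(1-M/\mu_j)\leq2n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{subsch}]
As in \cite{HL}, we replace the $V_j$ one at a time by $X\cap D_j$, where $D_j$ is defined by a general linear combination of the forms cutting out $V_j$. Then $D_j$ does not contain the image of $f$. Let $W$ be a component of the intersection of $X$ with $k$ of the other targets, where $0\leq k\leq m$. If $W\subset V_j$, then $\dim W\leq m-k-1$. Otherwise $W\not\subset D_j$, and so $\dim(W\cap D_j)\leq m-k-1$. Thus the dimension hypothesis is preserved at each step. At the end, at most $m$ of the $D_j$ pass through any point of $X$.

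Passing from $V_j$ to $D_j$ does not decrease $m_f$, up to $O(1)$, and does not decrease $N_f-N_f^{[M]}$. The result now follows from the First Main Theorem, together with Theorem \ref{mthm} if $q>2m$.
\end{proof}

\section{Bounding the truncation level from below}\label{examples}

Our examples rest on the maximal rank theorem for rational curves, due to Hirschowitz \cite{Hir} for $n=3$ and to Ballico and Ellia \cite{BE4,BE} for $n\geq4$. It states that if $e\geq n\geq3$ and $\Gamma\subset\PP^n$ is a general non-singular rational curve of degree $e$, then for every $t\geq1$ the restriction map
\[
H^0(\PP^n,\OO(t))\to H^0(\Gamma,\OO_\Gamma(t))
\]
is injective or surjective. The following theorem contains inequality \eqref{lowereq}.

\begin{theorem}\label{lower}
Let $n,d\geq2$. There are hypersurfaces $D_1,\ldots,D_{3n}$ of degree $d$ in general position in $\PP^n$, and a morphism $\phi:\PP^1\to\PP^n$ with
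\[
e:=\deg\phi^*\OO(1)\geq\frac{d^{n-1}}{2\cdot n!},
\]
such that each $\phi^*D_j$ is one of the divisors $de[0]$, $de[1]$, $de[\infty]$. For these hypersurfaces, the following hold.
\begin{enumerate}
\item If \eqref{Pneq} holds with level $M$ for all $f$ as in Corollary \ref{Pn}, even with $2n+1$ in place of $2n$, then $M\geq d^n/(12\cdot n!)$.
\item There is a non-constant entire curve, lying in none of the $D_j$, which is ramified to order at least $d^n/(2\cdot n!)$ over each of them.
\item Any constant which can replace $\kappa^{n^2}d^{n-1}$ in Theorem \ref{ff}, with $X=\PP^n$ and $m=n$, is at least $ne$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first find $\phi$, with $e$ as stated and with image $\Gamma$, having two properties:
\begin{itemize}
\item[(a)] $\Gamma$ is the common zero set of $H^0(\PP^n,\cI_\Gamma(d))$;
\item[(b)] for each $a\in\{0,1,\infty\}$, there is a form $P_a$ of degree $d$ whose pull-back has divisor $de[a]$.
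\end{itemize}

If $n=2$, take $\phi(s:t)=(s^d:(s-t)^d:t^d)$. Then $e=d$ and $\deg\Gamma\leq d$, and we take the $d$-th powers of the coordinates for the $P_a$.

If $n\geq3$, put
\[
e=\left\lfloor\frac{\binom{n+d-1}n-1}{d-1}\right\rfloor.
\]
The binomial coefficient is at least $n(d-1)+1$ and at least $d^n/n!$. Hence the fraction is at least $n$ and at least $d^{n-1}/n!$. It follows that $e\geq n$ and $e\geq d^{n-1}/(2\cdot n!)$. Let $\phi$ parametrize a general non-singular rational curve $\Gamma$ of degree $e$. Since $(d-1)e+1\leq\binom{n+d-1}n$, the maximal rank theorem gives $H^1(\cI_\Gamma(d-1))=0$. We also have $H^2(\cI_\Gamma(d-2))=H^1(\OO_\Gamma(d-2))=0$, and $H^i(\cI_\Gamma(d-i))=0$ for $i\geq3$. Thus $\cI_\Gamma$ is $d$-regular. Therefore $\cI_\Gamma(d)$ is globally generated and $H^1(\cI_\Gamma(d))=0$, which give (a) and (b).

Now choose $a_1,\ldots,a_{3n}$ so that each of $0,1,\infty$ occurs $n$ times. Let $D_j$ be defined by $P_{a_j}+G_j$, where $G_1,\ldots,G_{3n}$ are general elements of $H^0(\cI_\Gamma(d))$. Then $\phi^*D_j=de[a_j]$, so at most $n$ of the $D_j$ pass through any point of $\Gamma$. By (a), passing through a given point outside $\Gamma$ is a condition of codimension one on each $G_j$. Since $\PP^n$ has dimension $n$, no $n+1$ of the $D_j$ have a common point outside $\Gamma$. Thus the $D_j$ are in general position.

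To prove (1), let $f=\phi\circ g$, where $g$ is a transcendental meromorphic function. Then $T_f(r)=eT_g(r)+O(1)$ and $N_f^{[M]}(r,D_j)\leq MT_g(r)+O(1)$. The assumed inequality therefore gives $(n-1)e\leq3nM/d$, whence
\[
M\geq\frac{de}6\geq\frac{d^n}{12\cdot n!}.
\]
The same curve $f$ proves (2). For (3), apply the inequality of Theorem \ref{ff} to $\phi$ itself. Here $q-2m=n$, the genus is zero, and $|S|=3$.
\end{proof}

\end{document}
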